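\documentclass[12pt]{article}
\usepackage{amsmath, amssymb}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\CHM}{\operatorname{CHM}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\IC}{\operatorname{IC}}
\newcommand{\Eu}{\operatorname{Eu}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\pH}{{}^p\!H}
\newcommand{\sss}[1]{\bigskip\noindent(#1)\ }
\newcommand{\Pf}{\smallskip\noindent{\it Proof.}\quad}

\begin{document}

\title{\bf Relative correspondences and the generic double cover}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Chow motives over a projective variety form, up to a
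nilpotent ideal, a full subcategory of the Chow motives over a field.
The functor takes a variety over the base to the anti-invariant part of its
generic double cover, and it turns perverse degree into cohomological degree.
As an application we prove that, over the complex numbers, the motivic
decomposition conjecture of Corti and Hanamura is equivalent to the
nilpotence conjecture for correspondences on smooth projective varieties.
\end{abstract}

Let $S$ be a variety over a field $k$ of characteristic zero, and let $X$, $Y$
be smooth varieties with projective maps to $S$. A relative correspondence
from $X$ to $Y$ is a cycle class on $X\times_S Y$. Corti and Hanamura [5]
made these classes the morphisms of a category $\CHM(S)$ of Chow motives over
$S$, with a realization functor $\rho$ to constructible complexes. Hanamura
[14] refined their composition to the level of cycle complexes, as a
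foundation for mixed motivic sheaves. The central problem about $\CHM(S)$
is to lift the decomposition theorem of [2]. Over $\CC$ and with rational
coefficients, the conjecture reads as follows.
\smallskip

(MD) {\it For $S$ quasi-projective, every object $M$ of $\CHM(S)$ is a finite
direct sum $\bigoplus M^i_Z$, indexed by integers $i$ and irreducible closed
subsets $Z\subset S$, such that $\rho(M^i_Z)[i]$ is an intersection complex
$\IC_Z(\mathcal{V}^i_Z)$. The $M^i_Z$ are unique up to isomorphism.}
\smallskip

In [5] such a decomposition is deduced from Grothendieck's standard
conjectures together with Murre's conjectures. Decompositions are known for
special maps, among them semismall maps [6] and certain abelian fibrations
[21]. Wildeshaus [25] and Cavicchi, D\'eglise and Nagel [4] obtain them by
gluing along a stratification, under hypotheses on the motives over each
stratum. In cohomology the projectors are known to be motivated [7].
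\bigskip

We show that the relative theory is contained in the absolute one, up to
nilpotents. It does not suffice to forget the base, because $X\times Y$
carries more cycles than $X\times_S Y$. A generic quadratic twist removes
the additional ones. Take $S\subset\PP^r$ projective, let $f$ be the generic
quartic form on $\PP^r$, and let $K$ be the field generated over $k$ by its
coefficients. Let $\tilde X$ be the double cover of $X_K$ obtained by
extracting the square root of $f$. It is a smooth projective variety over
$K$, of the same dimension as $X$. Write $h(\tilde X)^-$ for the part of
its motive on which the covering involution acts by $-1$.
\bigskip

\noindent{\bf Theorem A.}\quad{\it Let $S$ be projective of dimension $s$,
and take coefficients in any commutative ring containing $1/2$. The assignment
$h(X/S)\mapsto h(\tilde X)^-$ extends to an additive functor
$$\Phi:\CHM(S)\to\CHM(K)$$
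which commutes with Tate twists and has the following properties.

{\rm (1)} $\Phi$ is full.

{\rm (2)} A composition of $2^{s+1}-1$ morphisms in the kernel of $\Phi$ is zero.

{\rm (3)} Take rational coefficients and suppose $K$ embedded in $\CC$. There
is a faithful exact functor $\theta$ to vector spaces from the perverse
sheaves on $S(\CC)$ which are constructible over $\bar k$, such that
$H^i(\Phi M)=\theta(\pH^i\rho M)$ naturally in $M$.}
\bigskip

Thus the direct sum decompositions of $M$ are the same as those of the single
absolute motive $\Phi M$. Two relative motives are isomorphic if and only if
their images are. The decomposition of $M$ by perverse degree exists if and
only if $\Phi M$ has a Chow--K\"unneth decomposition.

The theorem allows us to determine the exact strength of (MD). Consider the
nilpotence conjecture and the conjecture of Kimura and O'Sullivan:
\smallskip

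(N) {\it On a smooth projective complex variety, every numerically trivial
self-correspondence of degree zero is nilpotent.}

(K) {\it Every Chow motive over $\CC$ is finite dimensional in the sense of}
[18].
\bigskip

\noindent{\bf Theorem B.}\quad{\it The statements {\rm (MD)}, {\rm (N)} and
{\rm (K)} are equivalent.}
\bigskip

Kimura proved that (K) implies (N). The converse is in [1] and [16] under the
additional assumption that the even K\"unneth projectors are algebraic.
In Theorem B no cycle is assumed to exist: (N) replaces both hypotheses of [5].
We do not prove any of the three conjectures. Our results concern
Chow groups, that is, the degree zero homology of the complexes of [14].
\bigskip

In \S 1 we construct $\Phi$ and prove that it is full, by computing the Chow
groups of the universal family. This is the spreading method of Voisin [24],
in the stratified form of [12]. In \S 2 we treat the kernel. We degenerate
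$f$ so that a fixed double cover of affine space appears at a generic point
of the support of a correspondence; this recovers the correspondence at that
point. The induction on supports which follows is of the kind used in [23].
In \S 3 we discuss realizations. The functor $\theta$ is the generic stalk of
a twisted Radon transform, cf.\ [3].

In \S 4 we apply $\Phi$ to the resolution of a cone, and obtain from (N) the
inverse Lefschetz operators which are needed to separate supports. The
argument combines Deligne's theorem on tensor categories [9], the idea of
Larsen's alternative [17], and the functor of Duflo and Serganova [11].
Theorem B is proved in \S 5.

\setcounter{section}{-1}
\section{Basic notions}

The field $k$ has characteristic zero. Chow groups have coefficients in a
commutative ring containing $1/2$, which is $\QQ$ from \S 3 on.

\sss{0.1}{\it Relative Chow motives} ([5], \S 2).\quad Let $S$ be
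quasi-projective. An object of $\CHM(S)$ is a triple $(X,e,a)$, with $X$
smooth over $k$ and projective over $S$, $e$ an idempotent relative
correspondence, and $a$ an integer. Put $h(X/S)(a)=(X,\mathrm{id},a)$. For $Y$
equidimensional,
$$\Hom\bigl(h(X/S)(a),\,h(Y/S)(b)\bigr)=\CH_{\dim Y+a-b}(X\times_S Y)\,.$$
The composite of $u\in\CH(X\times_S Y)$ and $v\in\CH(Y\times_S Z)$ is the
push-forward of $\delta_Y^!(u\times v)$, where $\delta_Y$ is the diagonal of
$Y$. A map $g$ over $S$ gives morphisms $g^*$ and $g_*$. If $S$ is projective,
push-forward from $X\times_S Y$ to $X\times Y$ is a functor to $\CHM(k)$.

For $Z\subset S$ closed, $\CHM(Z)$ is a full subcategory of $\CHM(S)$ closed
under direct summands. Its objects are said to be {\it supported on} $Z$.
\smallskip

(0.1.1) {\bf Lemma.}\quad{\it A morphism represented by a cycle lying over $Z$
factors through an object supported on $Z$.}

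\Pf Let $W\subset X\times_S Y$ be a subvariety over $Z$, and $W'$ a resolution
of $W$, with maps $g$, $g'$ to $X$, $Y$. Then $[W]=g'_*\circ g^*$ factors
through a twist of $h(W'/S)$.

\sss{0.2}{\it Lifting.}\quad Let $F$ be a full additive functor on a
pseudo-abelian category, and assume that each endomorphism killed by $F$ is
nilpotent. Then $F$ reflects isomorphisms and split epimorphisms, and each
finite direct sum decomposition of $F(M)$ comes from one of $M$. If $F(u)$ is
idempotent, it is the image of an idempotent which is a polynomial in $u$
without constant term. These are the usual properties of a quotient of a ring
by a nil ideal.

\sss{0.3}{\it Specialization} ([13], 20.3).\quad For a scheme of finite type
over a discrete valuation ring there is a homomorphism from the Chow group of
the generic fiber to that of the special fiber. For an equidimensional flat
closed subscheme, it takes the class of the generic fiber to the class of the
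special fiber. Properness is not needed.

Now let $\mathcal{P}$ be of finite type over an affine space $B$, and let
$\mathcal{W}_j\subset\mathcal{P}$ be equidimensional closed subschemes flat
over $B$. A linear relation among the classes of their generic fibers holds
also for their fibers over any point $b\in B(F)$, where $F$ is a field. To see
this, extend scalars to $F$ and specialize the coordinates one at a time.

\section{The functor $\Phi$}

In \S\S 1--3, $S$ is a closed subvariety of $\PP^r$.

\sss{1.1}{\it The generic double cover.}\quad Let $B$ be the affine space of
quartic forms on $\PP^r$, and $K=k(B)$. For a scheme $T$ over $S$ and
$f\in B(F)$, let $T_f$ be the subscheme $w^2=f$ of the total space of
$\mathcal{O}(2)$ on $T_F$. It is finite and flat of degree two over $T_F$, and
has the involution $\iota:w\mapsto -w$. These schemes form a flat family over
$B$, whose generic fiber we denote by $\tilde T$.

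The total space of the family is an affine bundle over a line bundle on $T$.
If $T$ is smooth, then so is the total space, and hence $\tilde T$ is smooth
over $K$.

On the Chow group of a product $\tilde X_1\times\cdots\times\tilde X_m$, the
superscript $-$ will denote the projection to the part on which each of the
involutions $\iota_1,\dots,\iota_m$ acts by $-1$.

\sss{1.2}{\it Definition of $\Phi$.}\quad For $u\in\CH(X\times_S Y)$ let
$\tilde u$ be its flat pull-back to
$(X\times_S Y)^\sim=\tilde X\times_{\tilde S}\tilde Y$. If
$\pi:\tilde Y\to Y_K$ is the covering map, then
$(\pi\times\pi)\,\delta_{\tilde Y}=\delta_Y\,\pi$. By the functoriality of
refined Gysin maps ([13], 6.6),
$$\delta_{\tilde Y}^!(\tilde u\times\tilde v)=\pi^!\,\delta_Y^!(u\times v)\,.$$
As flat pull-back commutes with proper push-forward, $u\mapsto\tilde u$ respects
composition. View $\tilde u$ as a correspondence on $\tilde X\times\tilde Y$.
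It commutes with $\iota$. We put
$$\Phi\bigl(h(X/S)\bigr)=\bigl(\tilde X,\tfrac12(1-\iota),0\bigr),\qquad
\Phi(u)=\tilde u^-=\tfrac12\bigl(\tilde u-(1\times\iota)_*\tilde u\bigr)\,,$$
and extend $\Phi$ to twists and direct summands.

\sss{1.3}{\it Cycles on products.}\quad Let $m$ be $2$ or $4$, and let
$X_1,\dots,X_m$ be varieties over $S$. Let $\mathfrak{m}$ be a partition of
$\{1,\dots,m\}$ into pairs. For a subvariety
$$W\subset\prod_{\{i,j\}\in\mathfrak{m}}X_i\times_S X_j$$
let $[W]_{\mathfrak{m}}$ be its flat pull-back to
$\prod(X_i\times_S X_j)^\sim$, viewed as a cycle on $\prod\tilde X_i$.
\smallskip

(1.3.1) {\bf Proposition.}\quad{\it The classes $[W]_{\mathfrak{m}}^-$ generate
$\CH(\tilde X_1\times\cdots\times\tilde X_m)^-$.}
\smallskip

For $m=2$ this is Theorem A (1). The case $m=4$ is used in \S 4.

\Pf Let $\mathcal{P}$ be the scheme of tuples $(x_1,w_1,\dots,x_m,w_m,f)$ with
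$x_i\in X_i$, $f\in B$ and $w_i^2=f(x_i)$. Its generic fiber over $B$ is
$\prod\tilde X_i$, and restriction to the generic fiber is surjective on Chow
groups.

For a partition $\mathfrak{p}$ of $\{1,\dots,m\}$, let
$P_{\mathfrak{p}}\subset\prod X_i$ be the locally closed set where $x_i$ and
$x_j$ have the same image in $S$ exactly when $i$, $j$ lie in the same block.
Let $\mathcal{Q}_{\mathfrak{p}}$ be the part of $\mathcal{P}$ over
$P_{\mathfrak{p}}$ where moreover $w_i=w_j$ for such $i$, $j$. Its translates
under the involutions cover the inverse image of $P_{\mathfrak{p}}$.

Quartic forms take independent values at any four distinct points. So
$\mathcal{Q}_{\mathfrak{p}}$ is an affine bundle over a vector bundle on
$P_{\mathfrak{p}}$, the latter having one coordinate $w$ for each block. By
[13], 1.9, its Chow group is generated by inverse images of subvarieties
$W^\circ\subset P_{\mathfrak{p}}$. Let $W$ be the closure of $W^\circ$, and
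$Q_W\subset\mathcal{P}$ the closure of its inverse image in
$\mathcal{Q}_{\mathfrak{p}}$. By localization the classes $[Q_W]^-$ generate
$\CH(\mathcal{P})^-$.

If a block has odd cardinality, the product of the involutions in that block
preserves $Q_W$. Then $[Q_W]^-=0$. If all blocks are pairs, the generic fiber
of $Q_W$ has the class $[W]_{\mathfrak{p}}$. The remaining case is a single
block with four elements. Take $\mathfrak{m}=\{\{1,2\},\{3,4\}\}$. Then
$[W]_{\mathfrak{m}}$ is the generic fiber of $[Q_W]+\iota_3\iota_4[Q_W]$, and the
projection of this cycle is $2[Q_W]^-$.

\section{The kernel of $\Phi$}

\sss{2.1}{\it A double cover of affine space.}\quad For $m\ge0$ let
$E\subset\BA^{m+1}$ be given by
$$y^2=1+\xi_1^3+\cdots+\xi_m^3\,.$$
Let $\Delta,\Gamma\subset E\times E$ be the graphs of the identity and of
$\iota:y\mapsto-y$.
\smallskip

(2.1.1) {\bf Lemma.}\quad{\it Let $T$ be of finite type over a field of
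characteristic zero, and $z\in\CH(T)$. If $([\Delta]-[\Gamma])\times z=0$ in
$\CH(E\times E\times T)$, then $z=0$.}

\Pf In $\PP^m$ the hyperplane at infinity and the closure of the cubic
$C=\{1+\sum\xi_i^3=0\}$ meet transversally. Blow up their intersection, which
is empty for $m\le1$. The strict transforms are disjoint, and $E$ extends to a
smooth projective double cover $\bar E$ branched along their union.

The boundary $\bar E-E$ has two pieces. One is a divisor fixed pointwise by
$\iota$. The other is a line bundle over the center of the blow-up, on which
$\iota$ acts by $-1$. So $\iota$ acts trivially on the Chow group of the
product of either piece with any scheme. By localization, the restriction
$$\CH(\bar E\times\bar E\times T)^-\to\CH(E\times E\times T)^-$$
is bijective, where the superscript refers to the two factors $E$. Thus
$([\bar\Delta]-[\bar\Gamma])\times z=0$.

Intersect with $\bar\Delta$ and push forward to $T$. The Lefschetz formula
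gives $cz=0$, with
$$c=\chi(\bar E)-\chi(\bar E^\iota)=2\,\chi(\BA^m-C)\,.$$
Here the boundary contributes nothing, its non-fixed part being a
$\mathbb{G}_m$-bundle. The variety $C$ is the Milnor fiber of $\sum\xi_i^3$, so
$\chi(C)=1-(-2)^m$. Hence $c=2(-2)^m$, which is invertible.

\sss{2.2}{\bf Proposition.}\quad{\it Let $Z\subset S$ be a reduced closed
subscheme, and $X$, $Y$ smooth varieties projective over $Z$. If
$u\in\CH(X\times_Z Y)$ and $\Phi(u)=0$, then $u$ vanishes on the fiber over
each generic point $\eta$ of $Z$.}

\Pf Write $u=\sum n_j[W_j]$. Choose a smooth affine neighborhood $U$ of $\eta$
in $Z$, of dimension $m$, contained in a standard affine chart of $\PP^r$.
After shrinking $U$, we may assume that $m$ of the affine coordinates
$s_1,\dots,s_m$ define an \'etale map $U\to\BA^m$, and that $X$, $Y$ and the
$W_j$ are flat over $U$. Put $F=k(\eta)$. Let $x\in U(F)$ be the tautological
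point, with ideal $I\subset\mathcal{O}(U_F)$, and let $c_i=s_i(x)$.

Consider the deformation to the normal cone
$$\mathcal{U}=\Spec\,\mathcal{O}(U_F)[t,\,I/t]\,.$$
It is flat over $F[t]$, with generic fiber $U_{F(t)}$. Its fiber over $t=0$ is
$\BA^m_F$, with coordinates $\xi_i=(s_i-c_i)/t$, and this fiber maps to the
point $x$. Let $\mathcal{E}\to\mathcal{U}$ be the double cover
$y^2=1+\sum\xi_i^3$. The polynomial
$$f=t^4+t\sum_{i=1}^m(s_i-c_i)^3=t^4\Bigl(1+\sum\xi_i^3\Bigr)$$
defines a point of $B(F(t))$. For $T$ flat over $U$, the scheme
$T\times_U\mathcal{E}$ is flat over $F[t]$. Its generic fiber is $T_f$, by
$w=t^2y$, and its special fiber is $E\times T_\eta$.

By (0.3) the hypothesis $\Phi(u)=0$ gives
$$\sum n_j\bigl([(W_j)_f]-(1\times\iota)_*[(W_j)_f]\bigr)=0
\quad\text{in }\CH(X_f\times Y_f)\,.$$
Restrict this relation to the open set lying over $U\times U$, and specialize
it to $t=0$ in $(X_U\times_U\mathcal{E})\times_{F[t]}(Y_U\times_U\mathcal{E})$.
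The flat subscheme $(W_j)_U\times_U\mathcal{E}$ has special fiber
$\Delta\times(W_j)_\eta$. We obtain
$$([\Delta]-[\Gamma])\times u_\eta=0\quad\text{in }
\CH(E\times E\times X_\eta\times_F Y_\eta)\,,$$
and (2.1.1) applies.

\sss{2.3}{\it Proof of Theorem A (2).}\quad Let $\mathcal{I}$ be the kernel of
$\Phi$. Let $\mathcal{D}_m$ be the ideal of morphisms which factor through an
object supported on a closed set of dimension $\le m$. So $\mathcal{D}_s$
contains all morphisms, and $\mathcal{D}_{-1}=0$. We claim that
$$\mathcal{D}_m\circ\mathcal{I}\circ\mathcal{D}_m\subset\mathcal{D}_{m-1}\,.$$
A composite on the left has a factor $u\in\mathcal{I}$ whose source and target
are supported on one closed set $Z$ of dimension $\le m$. By (2.2) and
localization, $u$ is represented by a cycle lying over a nowhere dense closed
subset of $Z$. By (0.1.1), $u\in\mathcal{D}_{m-1}$. This proves the claim.

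By induction $\mathcal{I}^{2^j-1}\subset\mathcal{D}_{s-j}$. Take $j=s+1$.
\smallskip

{\it Remark.}\quad The kernel is not zero in general. The ramification divisor
of $\tilde X$ is fixed by $\iota$ and represents $\mathcal{O}(2)$, so $\Phi$ kills
multiplication by the hyperplane class.

\section{Realization}

From now on the coefficients are rational, and $K$ is embedded in $\CC$. The
generic form $f$ becomes a complex quartic whose coefficients are
algebraically independent over $\bar k$. Cohomology of motives over $K$ is
singular cohomology. We call a complex on $S(\CC)$ {\it constructible over
$\bar k$} if it is constructible for a stratification defined over $\bar k$.
This holds for each $\rho M$.

\sss{3.1}{\it The functor $\Theta$.}\quad Let $Q=\{f=0\}$ and
$S^\circ=S(\CC)-Q$. Let $\mathcal{L}$ be the rank one local system on $S^\circ$
defined by the double cover. Put
$$\Theta(C)=R\Gamma_c(S^\circ,\,C\otimes\mathcal{L})\,.$$
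For $p:X\to S$, the anti-invariant part of the direct image of
$\QQ_{\tilde X}$ on $S(\CC)$ is the extension by zero of
$Rp_*\QQ\otimes\mathcal{L}$. A morphism between two such extensions is
determined over $S^\circ$, where the cover is \'etale. Therefore
$$H^i(\Phi M)=H^i\,\Theta(\rho M)\,,$$
naturally in $M$.

\sss{3.2}{\bf Proposition.}\quad{\it Let $P\neq0$ be a perverse sheaf
constructible over $\bar k$. Then $H^i\Theta(P)=0$ for $i\neq0$, and
$H^0\Theta(P)\neq0$.}

\Pf Take a Whitney stratification defined over $\bar k$ and adapted to $P$.
The hypersurface $Q$ is transversal to it, and $\mathcal{L}$ has monodromy $-1$
around $Q$. So the extension by zero of $P\otimes\mathcal{L}$ agrees with its
derived direct image. As $S^\circ$ is affine, Artin's theorem and its dual
([2], 4.1) give the vanishing.

It follows that $\dim H^0\Theta(P)=\chi_c(S^\circ,P)$. By Kashiwara's index
formula and the positivity of the characteristic cycle of a perverse sheaf
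([10], \S\S 4.3, 5.2), the stalkwise Euler characteristic of $P$ is a sum
$$\sum_Z m_Z\,(-1)^{\dim Z}\Eu_Z\,.$$
Here $Z$ runs over closures of strata, $\Eu_Z$ is the local Euler obstruction,
and the $m_Z$ are non-negative and not all zero.

Let $\hat Z$ be the Nash blow-up of $Z$, $\Omega$ its Nash cotangent bundle,
$m=\dim Z$, and $h$ the hyperplane class. MacPherson's formula [20] for $Z$ and
for its transversal section by $Q$ (see [22]) gives
$$(-1)^m\chi_c(S^\circ,\Eu_Z)
=(-1)^m\int_{\hat Z}\frac{c(\Omega^\vee)}{1+4h}
=\int_{\hat Z}c_m(\Omega(4))\,.$$
The bundle $\Omega(2)$ is a quotient of the pull-back of $\Omega_{\PP^r}(2)$, so
it is globally generated. Hence the last number, which equals
$\sum_i\int c_i(\Omega(2))(2h)^{m-i}$, is at least $2^m\deg Z>0$.
\smallskip

Thus $\theta=H^0\Theta$ is exact and faithful, and
$H^i\Theta(C)=\theta(\pH^iC)$. This completes the proof of Theorem A. Together
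with (0.2) it gives the following.

\sss{3.3}{\bf Corollary.}\quad{\it An object $M$ of $\CHM(S)$ is a direct sum of
objects $M^i$ with $\rho(M^i)[i]$ perverse if and only if $\Phi M$ has a
Chow--K\"unneth decomposition.}

\section{Nilpotence and the cone over a variety}

In this section we assume (N). We take $k$ to be a countable algebraically
closed subfield of $\CC$, so that $K$ can be embedded in $\CC$ over $k$.
Extension of the ground field is injective on rational Chow groups and does not
affect numerical triviality. So (N) holds over $K$, and (0.2) applies to the
functor from $\CHM(K)$ to the category $\mathcal{N}$ of numerical motives over
$K$.

\sss{4.1}{\it Two fiber functors.}\quad The category $\mathcal{N}$ is abelian
and semisimple [15]. Each of its objects is killed by a Schur functor, since
this is so modulo homological equivalence. By Deligne's theorem ([9], 0.6),
$\mathcal{N}$ with complex coefficients is therefore the category of
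representations $\operatorname{Rep}(G,\varepsilon)$ of an affine supergroup
scheme. Let $\omega$ be the underlying super vector space. Cohomology, graded
by parity, is a second tensor functor $H$ from $\CHM(K)$ to super vector
spaces. We write $\dim_\pm$ and $\rk_\pm$ for dimension and rank on the even
and odd parts.
\smallskip

(4.1.1) {\bf Lemma.}\quad{\it {\rm (1)} One has
$\dim_\pm\omega(M)=\dim_\pm H(M)$ for all $M$.

{\rm (2)} For a morphism $u$ one has $\rk_\pm\omega(u)\le\rk_\pm H(u)$. If
equality holds for both signs, there is a morphism $v$ with $H(uvu)=H(u)$.}

\Pf (1) The Schur functor $S_\lambda$ kills a super vector space of dimension
$p|q$ exactly when $\lambda$ contains the box $(p+1,q+1)$ ([9], 1.9). By (N),
each of $S_\lambda\omega(M)=0$ and $S_\lambda H(M)=0$ is equivalent to
$S_\lambda M=0$.

(2) By semisimplicity there is $v$ with $uvu=u$ in $\mathcal{N}$. By (0.2) we can
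choose it so that $e=vu$ is idempotent in $\CHM(K)$. Using (1),
$$\rk_\pm\omega(u)=\rk_\pm\omega(e)=\rk_\pm H(e)\le\rk_\pm H(u)\,.$$
In the case of equality $H(u)$ and $H(e)$ have the same kernel, so
$H(ue)=H(u)$.

\sss{4.2}{\bf Proposition.}\quad{\it Let $Y\subset\PP^{r-1}$ be a smooth
connected projective variety of positive even dimension, and
$L:h(Y_K)\to h(Y_K)(1)$ the multiplication by the hyperplane class. Then
$\rk_+\omega(L)=\rk_+H(L)$.}

\Pf Let $S\subset\PP^r$ be the cone over $Y$, and $X\to S$ the blow-up of the
vertex. Then $X$ is smooth of odd dimension $n$, the exceptional divisor is
$i:Y\to X$, and $X\times_S X$ is the union of $\Delta_X$ and $Y\times Y$. Put
$M=\Phi h(X/S)$ and $A=\Phi h(Y/S)$. The latter is the tensor product of
$h(Y_K)$ with an Artin motive of rank one. We have morphisms
$$\alpha=\Phi(i_*):A(-1)\to M\,,\qquad\beta=\Phi(i^*):M\to A\,,$$
and $\beta\alpha$ is induced by $-L$.
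\smallskip

{\it Step 1. A simple summand $V$ of $M$.} By Theorem A (1), each morphism
$M\to A(-1)$ factors through $\beta$, and
$$\End(M)=\QQ+J\,,\qquad J=\alpha\circ\Hom(A,A(-1))\circ\beta\,.$$
So $J$ is a two-sided ideal, stable under transposition. Pass to
$\mathcal{N}$. There $J$ is generated by a central idempotent $e$, equal to its
transpose. Put
$$C=eM\,,\qquad V=(1-e)M\,.$$
The Poincar\'e pairing restricts to a non-degenerate symmetric pairing
$V\otimes V\to\one(-n)$, and every endomorphism of $V$ is a scalar. Choose
$\sigma$ with $\alpha\sigma\alpha=\alpha$. Then $\alpha\sigma\in J$, whence
$$(1-e)\,\alpha=0\,.\eqno{(4.2.a)}$$
Since $e=e^2$ factors through $\beta\alpha$,
$$\dim_\pm\omega(C)\le\rk_\pm\omega(L)\,.\eqno{(4.2.b)}$$

Let $p|q$ be the dimension of $\omega(V)$. The map $\pH^n\rho(i_*)$ is not
surjective, its source being supported at the vertex. By Theorem A (3),
$H(\alpha)$ is not surjective in the odd degree $n$. So
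$$\dim_-\omega(C)\le\rk_-H(L)\le\rk_-H(\alpha)<\dim_-H(M)\,,$$
and $q>0$. In particular $V$ is simple, also with complex coefficients. The
number $q$ is even because the pairing is symplectic on the odd part. The
number $p$ is even as well. Indeed $V$ and the isomorphism
$V\cong V^\vee(-n)$ lift to $\CHM(K)$ by (0.2); the Betti numbers of the lift
satisfy $b_j=b_{2n-j}$, and $n$ is odd.
\smallskip

{\it Step 2. One has $\dim\End(V\otimes V^\vee)\le3$.} This space is isomorphic
to $\Hom(\one(-2n),V^{\otimes4})$, which is the image of
$\CH_{2n}(\tilde X^4)^-$ under $(1-e)^{\otimes4}$. We use the generators
$[W]^-_{\mathfrak{m}}$ of (1.3.1). A subvariety $W\subset(X\times_S X)^2$ of
dimension $2n$ is either $\Delta_X\times\Delta_X$, or one of its two projections
lies in $Y\times Y$. In the second case $[W]^-_{\mathfrak{m}}$ factors through
$\alpha$ in one of the four tensor factors, and its image vanishes by (4.2.a).
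There remains one class for each of the three partitions $\mathfrak{m}$.
\smallskip

{\it Step 3. One has $p=0$.} Suppose not, so that $p,q\ge2$. Let $\mathfrak{g}$
be the Lie superalgebra of the image of $G$ in $GL(\omega V)$. The group
preserves the pairing up to a character. Hence
$\mathfrak{g}\subset\osp\oplus\CC$, where $\osp=\osp(\omega V)$.

The $G$-module $\End(\omega V)$ is the direct sum of $\osp$ and the self-adjoint
operators, and the latter contain the scalars as a proper submodule. By
semisimplicity and Step 2, the module $\osp$ is simple. The odd part of
$\mathfrak{g}$ is not zero, for otherwise the even part of $\omega V$ would be a
submodule. So the submodule $\mathfrak{g}\cap\osp$ is not zero, and
$\mathfrak{g}\supset\osp$.

Choose a non-zero isotropic even vector $v$ and a non-zero odd vector $w$ in
$\omega V$. They span a totally isotropic subspace. The element $x=v\wedge w$
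of $\wedge^2\omega V\cong\osp$ is thus a non-zero odd operator with $x^2=0$. On
the rigid tensor category generated by $V$, the functor
$$\omega_x=\Ker x/\operatorname{Im}x$$
is a tensor functor to super vector spaces, by the K\"unneth formula. It kills
no non-zero object $N$, because $\one$ is a direct summand of
$N\otimes N^\vee$. So $\omega_x(V)$ and $\omega(V)$ are killed by the same Schur
functors, and have the same dimension. This contradicts $x\neq0$.
\smallskip

From $p=0$, (4.1.1) and (4.2.b) we conclude
$$\rk_+H(L)\le\dim_+H(M)=\dim_+\omega(C)\le\rk_+\omega(L)\le\rk_+H(L)\,.$$

\sss{4.3}{\bf Proposition.}\quad{\it Under {\rm (N)}, the standard conjecture
of Lefschetz type holds for every smooth projective complex variety.}

\Pf Let $Y$ be connected of dimension $d>0$, with hyperplane class $L$, and
choose $k$ so that both are defined over it. We apply (4.2) to $Y\times Y$ in
its Segre embedding, and use the resulting $K$ and $\omega$. After choosing
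bases of the Tate twists, $H(L)$ and $\omega(L)$ are nilpotent operators on the
even and odd parts of $H(Y)$ and $\omega(Y)$. Let $a^\pm_j$, resp.\ $b^\pm_j$,
be the dimension of $\Ker L^j/\Ker L^{j-1}$ on these parts.

The kernel of $L\otimes1+1\otimes L$ on the tensor square of a vector space has
the dimension of the centralizer of $L$, which is the sum of the squares of
these numbers. So (4.2) says that
$$\sum_{\pm}\sum_j(a^\pm_j)^2=\sum_{\pm}\sum_j(b^\pm_j)^2\,.$$
Fix a sign. The sequence $a_j$ is non-increasing, and
$c_l=\sum_{j\le l}(b_j-a_j)\ge0$ by (4.1.1). Summation by parts gives
$$\sum_j(b_j^2-a_j^2)=\sum_j(b_j-a_j)^2+2\sum_l(a_l-a_{l+1})\,c_l\,,$$
in which all terms on the right are non-negative. Hence $a_j^\pm=b_j^\pm$.

Thus $\omega(L^l)$ and $H(L^l)$ have the same ranks for each $l$. By (4.1.1)
there is a correspondence $v$ with $L^lvL^l=L^l$ on cohomology. It induces the
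inverse of the hard Lefschetz isomorphism $L^l:H^{d-l}(Y)\to H^{d+l}(Y)$. The
existence of such correspondences is the Lefschetz conjecture ([19], \S 2).

\section{Motivic decomposition}

The Lefschetz conjecture for all complex varieties implies that the K\"unneth
projectors are algebraic, and that homological and numerical equivalence agree
[19]. Both statements descend to $K$; for the first one, average over the
Galois group. Homological motives over $K$ then form a semisimple category, in
which a simple object has cohomology in one degree.

\sss{5.1}{\bf Proposition.}\quad{\it Assume the Lefschetz conjecture for all
complex varieties. Let $k$ be as in \S 4, $S$ projective, and $M$ an object of
$\CHM(S)$ such that $\Phi M$ is simple modulo homological equivalence. Then
$$\rho M\cong\IC_Z(\mathcal{V})[-i]\neq0$$
for some $Z$, $\mathcal{V}$ and $i$. Moreover there is a morphism $u:N\to M$,
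with $N$ supported on $Z$, such that $\Phi(u)$ is a split epimorphism modulo
homological equivalence.}

\Pf The cohomology of $\Phi M$ lies in one degree $i$. By Theorem A (3),
$\rho M[i]$ is a non-zero perverse sheaf, and by [2] it is semisimple. Let $P$
be a simple summand and $Z$ its support.

Write $M=(X,e,a)$, with $p:X\to S$. Let $g:T\to X$ be the disjoint union of
resolutions of the components of $p^{-1}(Z)$. The non-zero subspace
$\theta(P)$ of $H(\Phi M)\subset H(\tilde X)$ consists of classes which vanish
over $S-Z$. By Deligne's theorem on Gysin maps ([8], 8.2.8), such classes lie in
the image of $H(\tilde T)$.

Let $N$ be the sum of the motives of the components of $T$, twisted so that
$u=e\circ g_*$ is a morphism $N\to M$. We have shown that $H(\Phi u)\neq0$. By
simplicity, $\Phi(u)$ is a split epimorphism modulo homological equivalence. By
Theorem A (3), $\pH^i\rho(u)$ is surjective, so $\rho M$ is supported on $Z$.
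As $P$ was arbitrary, all simple summands have the same support.

\sss{5.2}{\bf Corollary.}\quad{\it Under the assumptions on $k$, $S$ and the
Lefschetz conjecture in {\rm (5.1)}, an object $M$ has a decomposition as in
{\rm (MD)} provided that a decomposition of the homological motive $\Phi M$
into simple objects lifts to $\CHM(K)$.}

\Pf Lift it further to $M$ by Theorem A, and apply (5.1).

\sss{5.3}{\it Proof of Theorem B.}\quad (N)$\Rightarrow$(MD). Suppose first
that $S$ is projective over $\CC$. Any finite set of objects and morphisms of
$\CHM(S)$ is defined over a field $k$ as in \S 4. If $\rho$ kills an
endomorphism $u$, then $\Phi(u)$ is homologically trivial, so $u$ is nilpotent
by (N) and Theorem A (2). Thus $\End(M)$ is an extension of a finite
dimensional algebra by a nil ideal. It follows that each object is a finite
direct sum of objects with local endomorphism rings.

Let $M$ be indecomposable, and take a model over $k$. By (0.2), $\Phi M$ is
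indecomposable, and remains so modulo homological equivalence. By (4.3) we may
apply (5.1). The morphism $u$ given there is a split epimorphism, by two
applications of (0.2). We have proved:
\smallskip

(*)\quad An indecomposable object $M$ is supported on an irreducible closed set
$Z$, and $\rho M\cong\IC_Z(\mathcal{V})[-i]\neq0$ for some $\mathcal{V}$ and $i$.
\smallskip

Now let $S$ be open in a projective variety $\bar S$. Each smooth $X$ projective
over $S$ is the restriction of a smooth $\bar X$ projective over $\bar S$. The
restriction functor is full, so it takes an object with local endomorphism ring
to another such object or to zero. Hence the Krull--Schmidt theorem holds in
$\CHM(S)$, and its indecomposable objects are the non-zero restrictions of
those of $\CHM(\bar S)$. If the restriction is not zero, the support $Z$ meets
$S$. Therefore (*) holds over $S$.

Collecting the indecomposable summands of $M$ according to the pair $(i,Z)$
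gives a decomposition as in (MD). Since no indecomposable object has zero
realization, every such decomposition arises in this way. Uniqueness follows
from the Krull--Schmidt theorem.
\smallskip

(MD)$\Rightarrow$(K). Take $S=\Spec\CC$. Let $P$ be a motive without
cohomology. In $\one\oplus P\oplus\one(-1)$ the summand $P$ can be put in degree
$0$ or in degree $2$. By uniqueness $\one\oplus P\cong\one$, so $P=0$. Now write
an arbitrary motive as $M^+\oplus M^-$, according to the parity of $i$. High
exterior powers of $M^+$ and high symmetric powers of $M^-$ have no cohomology,
and hence vanish.
\smallskip

(K)$\Rightarrow$(N) is [18], Proposition 7.5.
\bigskip

\noindent{\bf References.}
\smallskip

[1] Andr\'e, Y. and Kahn, B.: Nilpotence, radicaux et structures mono\"\i dales,
Rend. Sem. Mat. Univ. Padova 108 (2002), 107--291.

[2] Beilinson, A., Bernstein, J. and Deligne, P.: Faisceaux pervers,
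Ast\'erisque 100 (1982).

[3] Brylinski, J.-L.: Transformations canoniques, dualit\'e projective,
th\'eorie de Lefschetz, transformations de Fourier et sommes
trigonom\'etriques, Ast\'erisque 140--141 (1986), 3--134.

[4] Cavicchi, M., D\'eglise, F. and Nagel, J.: Motivic decompositions of
families with Tate fibers: smooth and singular cases, arXiv:2007.11447.

[5] Corti, A. and Hanamura, M.: Motivic decomposition and intersection Chow
groups I, Duke Math. J. 103 (2000), 459--522.

[6] de Cataldo, M. and Migliorini, L.: The Chow motive of semismall
resolutions, Math. Res. Letters 11 (2004), 151--170.

[7] --- : The projectors of the decomposition theorem are motivated, Math. Res.
Letters 22 (2015), 1061--1088.

[8] Deligne, P.: Th\'eorie de Hodge III, Publ. Math. IHES 44 (1974), 5--77.

[9] --- : Cat\'egories tensorielles, Moscow Math. J. 2 (2002), 227--248.

[10] Dimca, A.: Sheaves in Topology, Springer, 2004.

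[11] Duflo, M. and Serganova, V.: On associated variety for Lie superalgebras,
arXiv:math/0507198.

[12] Fu, L., Laterveer, R., Vial, C. and Shen, M.: The generalized Franchetta
conjecture for some hyper-K\"ahler varieties, arXiv:1708.02919.

[13] Fulton, W.: Intersection Theory, Springer, 1984.

[14] Hanamura, M.: Cycle theory of relative correspondences, arXiv preprint,
2014.

[15] Jannsen, U.: Motives, numerical equivalence, and semi-simplicity, Invent.
Math. 107 (1992), 447--452.

[16] --- : On finite-dimensional motives and Murre's conjecture, in Algebraic
Cycles and Motives, Vol. 2, Cambridge Univ. Press, 2007.

[17] Katz, N.: Larsen's alternative, moments, and the monodromy of Lefschetz
pencils, in Contributions to Automorphic Forms, Geometry, and Number Theory,
Johns Hopkins Univ. Press, 2004.

[18] Kimura, S.: Chow groups are finite dimensional, in some sense, Math. Ann.
331 (2005), 173--201.

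[19] Kleiman, S.: Algebraic cycles and the Weil conjectures, in Dix Expos\'es sur
la Cohomologie des Sch\'emas, North-Holland, 1968, 359--386.

[20] MacPherson, R.: Chern classes for singular algebraic varieties, Ann. of
Math. 100 (1974), 423--432.

[21] Maulik, D., Shen, J. and Yin, Q.: Perverse filtrations and Fourier
transforms, Acta Math. 234 (2025).

[22] Sch\"urmann, J.: Chern classes and transversality for singular spaces, in
Singularities in Geometry, Topology, Foliations and Dynamics, Birkh\"auser, 2017.

[23] Vishik, A. and Zainoulline, K.: Motivic splitting lemma, Doc. Math. 13
(2008), 81--96.

[24] Voisin, C.: The generalized Hodge and Bloch conjectures are equivalent for
general complete intersections, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013),
449--475.

[25] Wildeshaus, J.: Intermediate extension of Chow motives of Abelian type,
Adv. Math. 305 (2017), 515--600.

\end{document}
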